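\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathbf B}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\Var}{\mathbf{Var}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dom}{dom}

\title{Lipschitz approximation of BV functions on Dirichlet spaces\\ and De Giorgi's theorem on the Wiener space}
\author{Claude}
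\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that on a local Dirichlet space with non-negative Bakry-\'Emery curvature, every function $f$ of bounded variation agrees with a $\lambda$-Lipschitz function outside a set of measure at most $\Var(f)/\lambda$. The constant is optimal and the space may be infinite dimensional. Under a Bakry-\'Emery gradient bound with an arbitrary constant, we obtain the same approximation up to a factor, together with weak type $(1,1)$ estimates on the heat semigroup-based Besov class $\B^{1,1/2}$. As an application, the perimeter measure of a set in the Wiener space is carried by countably many Lipschitz graphs, and the set has Ornstein-Uhlenbeck density $1/2$ at almost every point for this measure.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Motivation}

A function of bounded variation on $\R^n$ becomes Lipschitz after a change on a small set. More precisely, for every $\lambda>0$ there is a $\lambda$-Lipschitz function $g$ such that
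\begin{equation}\label{lusin}
\left|\{f\neq g\}\right|\le \frac{C_n}{\lambda}\,\Var(f),
\end{equation}
see \cite{Liu,AF,EG}. This Lusin type inequality is a basic tool for the fine structure of Sobolev and BV functions. It is proved by combining the Poincar\'e inequality on balls with a covering lemma. The argument needs a doubling measure, and its constant grows with the dimension.

Alonso Ruiz, Baudoin, Chen, Rogers, Shanmugalingam and Teplyaev \cite{ABCRST1} set out to build a BV theory on general Dirichlet spaces $(X,\mu,\E,\F)$, the Wiener space being one of the intended examples. They measure variation with the heat semigroup $P_t$, through the Besov seminorm
\begin{equation}\label{besov}
\|f\|_{1,1/2}=\sup_{t>0}\,t^{-1/2}\int_X P_t(|f-f(x)|)(x)\,d\mu(x).
\end{equation}
Their finer results \cite{ABCRST2} assume doubling. Without doubling, Lusin type approximation was obtained by Ambrosio, Bru\`e and Trevisan \cite{ABT} for $W^{1,p}$, $p>1$, on the Wiener space, and for $W^{1,2}$ on $\mathrm{RCD}(K,\infty)$ spaces. Shaposhnikov \cite{Sha} reached gradients in $L\log L$ on the Wiener space. To our knowledge, the case $p=1$, which is the one needed to study boundaries of sets, has remained open.

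We settle this case, with the best constant. Throughout, the Dirichlet space is conservative and local, and has a carr\'e du champ $|\nabla f|^2$. The notions of variation and of Lipschitz function are recalled in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:sharp}
Assume the Bakry-\'Emery condition
\begin{equation}\label{BE}
|\nabla P_tf|^2\le P_t\left(|\nabla f|^2\right),\qquad f\in\F,\ t>0.
\end{equation}
Let $\lambda>0$.
\begin{enumerate}
\item For every $f\in\F$ there is $g\in\F$ with $|\nabla g|\le\lambda$ such that the set $\Omega=\{f\neq g\}$ has finite measure, $|\nabla g|=\lambda$ a.e.\ on $\Omega$, and
\begin{equation}\label{sunrise}
\lambda\,\mu(\Omega)\le\int_\Omega|\nabla f|\,d\mu .
\end{equation}
\item For every $f\in BV(X)$, and in particular whenever $f\in L^1$ and $\|f\|_{1,1/2}<\infty$, there is a $\lambda$-Lipschitz function $g$ with $\Var(g)\le\Var(f)$ and
\[
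\mu(\{f\neq g\})\le\frac{\Var(f)}{\lambda}.
\]
\end{enumerate}
\end{theorem}

The theorem applies to the Wiener space, to all $\mathrm{RCD}(0,\infty)$ spaces and to all log-concave measures. Its first part is a version of F.~Riesz's rising sun lemma that holds in every dimension. Even on $\R^n$ we know of no earlier proof that the constant in \eqref{lusin} is bounded in $n$. It turns out to be $1$.

The function $g$ is the orthogonal projection of $f$ on the set of $\lambda$-Lipschitz functions, and the proof depends on this set being exactly invariant under $P_t$. Invariance is lost under negative curvature and in sub-Riemannian geometry. There one has instead the quasi Bakry-\'Emery condition, as it is called in \cite{ABCRST2}:
\begin{equation}\label{qBE}
|\nabla P_tf|\le\kappa\,P_t|\nabla f|,\qquad f\in\F,\ 0<t\le T,
\end{equation}
for some $\kappa\ge1$ and $T\in(0,\infty]$. We treat this case by a different method, a Calder\'on-Zygmund decomposition in which no balls appear. It controls the pointwise version of \eqref{besov},
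\[
f^\#(x)=\sup_{0<t\le T/8}\ t^{-3/2}\int_0^tP_s(|f-f(x)|)(x)\,ds .
\]

\begin{theorem}\label{thm:quasi}
Assume \eqref{qBE}. There is a constant $C$, depending only on $\kappa$, such that the following hold for every $\lambda>0$.
\begin{enumerate}
\item For $f\in BV(X)$, one has $\mu(\{f^\#>\lambda\})\le C\,\Var(f)/\lambda$.
\item For $f\in BV(X)$, there is a $\lambda$-Lipschitz function $g$ with
\[
\mu(\{f\neq g\})\le\frac C\lambda\left(\Var(f)+T^{-1/2}\|f\|_1\right).
\]
\item If $L$ is the generator of $\E$ and $f\in\F\cap L^1$, then
\[
\mu\left(\{|(-L)^{1/2}f|>\lambda\}\right)\le\frac C\lambda\left(\int_X|\nabla f|\,d\mu+T^{-1/2}\|f\|_1\right).
\]
\end{enumerate}
\end{theorem}

This covers $\mathrm{RCD}(K,\infty)$ spaces for every $K$. The third statement is the endpoint $s=1/2$ of the estimate in \cite{ABCRST1} which bounds $(-L)^sf$ in $L^1$, for $s<1/2$, by the Besov norm of $f$.

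The main application concerns sets of finite perimeter in an abstract Wiener space $(W,H,\gamma)$, introduced by Fukushima \cite{Fu}. In $\R^n$, De Giorgi's theorem says that the perimeter measure lives on countably many Lipschitz graphs, at points where the set has density $1/2$. In infinite dimension, Ambrosio, Miranda and Pallara \cite{AMP} obtained graphs of $W^{1,1}$ functions and left open whether they can be taken Lipschitz. Ambrosio and Figalli \cite{AFi} proved that $P_t\one_E\to1/2$ in $L^2(|D\one_E|)$, which gives pointwise convergence along subsequences. We complete both statements.

\begin{theorem}\label{thm:wiener}
Let $E\subset W$ be a Borel set of finite perimeter, and let $P_t$ be the Ornstein-Uhlenbeck semigroup.
\begin{enumerate}
\item The measure $|D\one_E|$ is carried by countably many $H$-Lipschitz graphs.
\item For every sequence $t_n\downarrow0$, one has $P_{t_n}\one_E(x)\to\frac12$ for $|D\one_E|$-a.e.\ $x$.
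\end{enumerate}
\end{theorem}

\subsection*{Structure of the paper}

Section~\ref{sec:prelim} fixes the framework and compares the variation with the seminorm \eqref{besov}. Theorem~\ref{thm:sharp} is proved in Section~\ref{sec:sharp}, where we also deduce a dimension-free formula for the $K$-functional of first order Sobolev spaces and a pointwise inequality of Haj{\l}asz type. Section~\ref{sec:quasi} contains the Calder\'on-Zygmund decomposition and the proof of Theorem~\ref{thm:quasi}. Section~\ref{sec:wiener} is devoted to the Wiener space. It uses Theorem~\ref{thm:sharp} but not Section~\ref{sec:quasi}.

We end with the sources of the ideas we use. The energy inequality for the projection on an invariant convex set goes back to Brezis and Stampacchia \cite{BS}, see also Ouhabaz \cite{Ou}. What we add is that the constraint is saturated wherever the projection moves the function, so that this energy inequality becomes a bound on a measure. Maximal functions like $f^\#$ are classical in $\R^n$ \cite{DSh}. The use of heat semigroup maximal functions for Lusin approximation is due to \cite{ABT}, and ergodic averages appear in this context in \cite{Sha}. Replacing averages over balls by a semigroup in the Calder\'on-Zygmund decomposition is an idea of Duong and McIntosh \cite{DM}, who work with doubling measures.

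Recently, Ouyang, Spector and Stockdale \cite{OSS} replaced covering arguments by an obstacle problem for $(-\Delta)^{1/2}$. This led to weak type $(1,1)$ bounds for the Riesz transform on every complete manifold \cite{CJLL} and in Gauss space \cite{GM}. In another direction, Chen, Duong, Li and Yan \cite{CDLY} obtain $L^p$ bounds, $p>2$, from a gradient estimate for the semigroup, without doubling. These Riesz transform bounds estimate $|\nabla f|$ in terms of $(-L)^{1/2}f$. Here we need the opposite direction, starting from $|\nabla f|\in L^1$, and we do not use them.

\section{Preliminaries}\label{sec:prelim}

We collect here the standard facts used later; see \cite[Chapter I]{BH} and \cite{BGL}. We write $\|\cdot\|_p$ for the norm of $L^p=L^p(X,\mu)$ and $\langle\cdot,\cdot\rangle$ for the inner product of $L^2$. Inequalities between functions hold almost everywhere, and suprema of families of functions are essential suprema.

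\subsection{Dirichlet forms}

As in \cite{ABCRST1}, $X$ is a good measurable space, for instance a Polish space, $\mu$ is $\sigma$-finite, and $(\E,\F)$ is a symmetric Dirichlet form on $L^2$. We assume that $\E$ is local and admits a carr\'e du champ $\Gamma:\F\times\F\to L^1$, normalized by $\E(f,g)=\int_X\Gamma(f,g)\,d\mu$. We put $|\nabla f|=\Gamma(f,f)^{1/2}$ and $\E(f)=\E(f,f)$.

One has $|\Gamma(f,g)|\le|\nabla f||\nabla g|$, and $f\mapsto|\nabla f|$ is sublinear and continuous from $\F$ to $L^2$. If $\psi$ is Lipschitz and $\psi(0)=0$, then $\Gamma(\psi(f),g)=\psi'(f)\Gamma(f,g)$. Moreover,
\begin{equation}\label{local}
|\nabla f|=0\quad\text{a.e.\ on }\{f=c\},\qquad c\in\R .
\end{equation}
Consequently the gradient of $f\vee g$, or of $f\wedge(g+c)$ with $c\geq0$, is at most $|\nabla f|\vee|\nabla g|$.

Let $L$ be the generator. If $f\in\dom L$, $|\nabla f|\in L^\infty$, and $\psi$ is $C^2$ with bounded derivatives and $\psi(0)=0$, then $\psi(f)\in\dom L$ and
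\begin{equation}\label{chain}
L\psi(f)=\psi'(f)Lf+\psi''(f)|\nabla f|^2 .
\end{equation}

\subsection{Heat semigroup}

The semigroup $P_t=e^{tL}$ is assumed to be conservative. We shall use its averages
\[
Q_t=\frac1t\int_0^tP_s\,ds,\qquad R_t=(I-tL)^{-1}=\int_0^\infty e^{-r}P_{rt}\,dr ,
\]
which satisfy $Q_t\le eR_t$ on non-negative functions. All these operators are symmetric and are given by probability kernels, and this defines expressions such as $P_t(|f-f(x)|)(x)$. Since $c\mapsto P_t(|f-c|)(x)$ is $1$-Lipschitz, a bound for it that holds a.e.\ for each rational $c$ may be evaluated at $c=f(x)$.

For $f,g\in L^2$ one has the covariance formula
\begin{equation}\label{cov}
P_t(fg)-P_tf\,P_tg=2\int_0^tP_s\Gamma(P_{t-s}f,P_{t-s}g)\,ds .
\end{equation}
For $G\ge0$ let $\M G=\sup_{t>0}Q_tG$. The maximal ergodic inequality of Hopf, Dunford and Schwartz \cite[VIII.7]{DS} states that
\begin{equation}\label{hopf}
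\mu(\{\M G>\lambda\})\le\|G\|_1/\lambda .
\end{equation}
Also $G\le\M G$, by strong continuity. Stein's maximal theorem \cite{St} states that $P^*G=\sup_{t>0}P_tG$ satisfies $\|P^*G\|_2\le C\|G\|_2$.

In what follows $C$ denotes a constant depending only on $\kappa$. Under \eqref{BE} we set $\kappa=1$ and $T=\infty$. The next lemma is well known, see \cite{BGL,BBBC}.

\begin{lemma}\label{lem:basic}
Under either \eqref{BE} or \eqref{qBE},
\begin{equation}\label{RP}
|\nabla P_tf|^2\le\frac{\kappa^2}{2(t\wedge T)}\,P_t(f^2),\qquad f\in L^2,\ t>0.
\end{equation}
Under \eqref{qBE}, for $f\in\F$, $c\in\R$ and $t\le T$,
\begin{equation}\label{LP}
P_t|f-c|\le|P_tf-c|+C\sqrt t\,P_t|\nabla f| .
\end{equation}
\end{lemma}

\begin{proof}
For $0<s<t\le T$ one has $|\nabla P_tf|^2\le\kappa^2P_s(|\nabla P_{t-s}f|^2)$. Integrating in $s$ and using \eqref{cov} gives \eqref{RP}. For $t>T$, apply this at time $T$ to $P_{t-T}f$.

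To prove \eqref{LP} we may assume $c\neq0$. Let $h=\sgn(f-c)$. Then $g=h+\sgn c$ is in $L^2$ and $|g|\le2$. By conservativeness,
\[
P_t|f-c|=(P_tf-c)P_th+\big(P_t(fg)-P_tf\,P_tg\big).
\]
By \eqref{qBE} and \eqref{RP}, the integrand in \eqref{cov} is at most $C(t-s)^{-1/2}P_t|\nabla f|$.
\end{proof}

\subsection{BV functions and Lipschitz functions}

\begin{definition}
For $f\in L^1$ let
\[
\Var(f)=\inf\Big\{\liminf_{n\to\infty}\int_X|\nabla f_n|\,d\mu\ :\ f_n\in\F\cap L^1,\ f_n\to f\text{ in }L^1\Big\},
\]
and let $BV(X)=\{f\in L^1:\Var(f)<\infty\}$. A real function is called $\lambda$-Lipschitz if it is an a.e.\ limit of functions $g_n\in\F$ with $|\nabla g_n|\le\lambda$.
\end{definition}

The class of $\lambda$-Lipschitz functions is closed under finite a.e.\ limits, since convergence in measure for an equivalent finite measure is metrizable. On an $\mathrm{RCD}(K,\infty)$ space these functions have versions that are $\lambda$-Lipschitz for the distance \cite{AGS}. On the Wiener space they have Borel versions with $|g(x+h)-g(x)|\le\lambda|h|_H$ for all $x\in W$ and $h\in H$ \cite{ES,Bog}. In both cases the cited results apply to the $g_n$, and one takes the upper limit of their versions. On the Wiener space this limit is finite on an $H$-invariant set of full measure, and one replaces it by $0$ elsewhere.

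The following comparison places our results in the Besov scale of \cite{ABCRST1}, where $\B^{1,1/2}(X)=\{f\in L^1:\|f\|_{1,1/2}<\infty\}$. It follows familiar lines \cite{Led,ABCRST2}, and we include the proof to show that doubling plays no role.

\begin{lemma}\label{lem:besov}
Under either \eqref{BE} or \eqref{qBE}, one has $\Var(f)\le C\|f\|_{1,1/2}$ for $f\in L^1$. Under \eqref{qBE}, one also has $\|f\|_{1,1/2}\le C(\Var(f)+T^{-1/2}\|f\|_1)$, so that $BV(X)=\B^{1,1/2}(X)$.
\end{lemma}

\begin{proof}
Let $\theta(a)=(3a-1)_+\wedge1$ and let $\mu(A)<\infty$. Then $\theta(P_t\one_A)\to\one_A$ in $L^1$ as $t\to0$. By \eqref{RP},
\[
\int_X|\nabla\theta(P_t\one_A)|\,d\mu\le\frac C{\sqrt t}\,\mu\big(\{|P_t\one_A-\one_A|\ge\tfrac13\}\big)\le\frac C{\sqrt t}\int_XP_t(|\one_A-\one_A(x)|)(x)\,d\mu(x).
\]
Since $\Var$ is sublinear and lower semicontinuous, $\Var(f)\le\int_0^\infty\Var(\one_{\{f>s\}})\,ds$ for $f\ge0$. Fatou's lemma along a sequence $t\to0$ gives the first claim for $f\geq0$, and we apply it to $f_+$ and $f_-$.

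For the converse let $f\in\F\cap L^1$ and $t\le T$. From $\langle f-P_tf,h\rangle=\int_0^t\E(f,P_sh)\,ds$ and \eqref{RP} we get $\|f-P_tf\|_1\le C\sqrt t\int_X|\nabla f|\,d\mu$. Now use \eqref{LP} with $c=f(x)$, and pass to $BV(X)$ by approximation. For $t>T$ the integral in \eqref{besov} is at most $2\|f\|_1$.
\end{proof}

\begin{example}
Condition \eqref{BE} holds for the Ornstein-Uhlenbeck form on the Wiener space, and on $\mathrm{RCD}(0,\infty)$ spaces \cite{AGS}, in particular for log-concave measures on $\R^n$. Condition \eqref{qBE} holds on the Wiener space with $\kappa=1$ and $T=\infty$, and on $\mathrm{RCD}(K,\infty)$ spaces with $\kappa=e^{|K|T}$ \cite{Sav}. It holds on the Heisenberg group with $\kappa>1$ and $T=\infty$ \cite{Li}. It passes to finite products, for instance to the product of the Heisenberg group and the Wiener space, which has neither a doubling measure nor a lower Ricci bound.
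\end{example}

\section{Sharp Lipschitz approximation}\label{sec:sharp}

In this section we assume \eqref{BE} and prove Theorem~\ref{thm:sharp}.

\subsection{Projection on Lipschitz functions}

Fix $\lambda>0$ and let
\[
\K=\{g\in L^2\ :\ |\nabla P_tg|\le\lambda\text{ for all }t>0\}.
\]
This set is closed, convex and invariant under $P_t$. A function $g\in\F$ belongs to $\K$ if and only if $|\nabla g|\le\lambda$. One implication is \eqref{BE}, and the other holds because $P_tg\to g$ in $\F$. Let $\Pi:L^2\to\K$ be the orthogonal projection. It is characterized by
\begin{equation}\label{VI}
\langle f-\Pi f,\,h-\Pi f\rangle\le0,\qquad h\in\K .
\end{equation}

\begin{lemma}\label{lem:energy}
If $f\in\F$ and $g=\Pi f$, then $g\in\F$ and $\E(f-g,g)\ge0$.
\end{lemma}

\begin{proof}
Let $\E_t(u,v)=t^{-1}\langle u-P_tu,v\rangle$. This is a non-negative symmetric form, and $\E_t(u,u)$ increases to $\E(u)$ as $t\downarrow0$, the limit being finite exactly when $u\in\F$. Taking $h=P_tg$ in \eqref{VI} gives $\E_t(g,g)\le\E_t(f,g)$. By the Cauchy-Schwarz inequality, $\E_t(g,g)\le\E_t(f,f)\le\E(f)$. Hence $g\in\F$, and we let $t\to0$.
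\end{proof}

The next lemma is the key point. If the gradient of $g$ leaves some room on a set, then after running the heat flow for a time $t$ there is room to raise $g$ there by about $\sqrt t$. The heat flow itself changes the left side of \eqref{VI} only by $O(t)$.

\begin{lemma}\label{lem:saturation}
If $f\in\F$ and $g=\Pi f$, then $|\nabla g|=\lambda$ a.e.\ on $\{f\neq g\}$.
\end{lemma}

\begin{proof}
Put $b=f-g\in\F$ and suppose that the conclusion fails. Replacing $f$ by $-f$ if necessary, we find $\eta\in(0,1)$ and a set $A$ with $0<\mu(A)<\infty$ on which $b>0$ and $|\nabla g|^2\le(1-\eta)\lambda^2$. Let $a_t=P_t\one_A$. By \eqref{BE},
\[
|\nabla P_tg|\le\lambda(1-\eta a_t)^{1/2}\le\lambda-\tfrac12\lambda\eta\,a_t .
\]
Let $\phi_t=(a_t-\frac12)_+$. By \eqref{RP}, $|\nabla\phi_t|\le t^{-1/2}\one_{\{a_t>1/2\}}$. Therefore
\[
h_t=P_tg+\tfrac14\lambda\eta\sqrt t\,\phi_t
\]
satisfies $|\nabla h_t|\le\lambda$, so $h_t\in\K$. With this choice, \eqref{VI} reads
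\[
\tfrac14\lambda\eta\,\langle b,\phi_t\rangle\le t^{-1/2}\langle b,g-P_tg\rangle=\sqrt t\,\E_t(b,g)\le\sqrt{t\,\E(b)\E(g)} .
\]
As $t\to0$ one has $\phi_t\to\frac12\one_A$ in $L^2$. It follows that $\int_Ab\,d\mu\le0$, a contradiction.
\end{proof}

To pass to BV functions we use a standard truncation argument, compare \cite{BC}.

\begin{lemma}\label{lem:contraction}
For $f,f'\in\F\cap L^1$ one has $\|\Pi f-\Pi f'\|_1\le\|f-f'\|_1$.
\end{lemma}

\begin{proof}
Let $g=\Pi f$, $g'=\Pi f'$ and $v=(-\ve)\vee(g-g')\wedge\ve$. At each point, $g-v$ equals $g'$ or $g\pm\ve$. By \eqref{local}, $g-v\in\K$, and likewise $g'+v\in\K$. Then \eqref{VI} gives $\langle f-g,v\rangle\ge0\ge\langle f'-g',v\rangle$. Hence
\[
\langle g-g',v\rangle\le\langle f-f',v\rangle\le\ve\|f-f'\|_1 .
\]
Divide by $\ve$ and let $\ve\to0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:sharp}}]
Let $f\in\F$, $g=\Pi f$ and $\Omega=\{f\neq g\}$. By Lemma~\ref{lem:saturation}, $\lambda^2\mu(\Omega)\le\E(g)<\infty$. By \eqref{local}, $|\nabla(f-g)|=0$ outside $\Omega$. Lemmas~\ref{lem:energy} and~\ref{lem:saturation} therefore give
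\[
0\le\E(f-g,g)=\int_\Omega\Gamma(f,g)\,d\mu-\lambda^2\mu(\Omega)\le\lambda\int_\Omega|\nabla f|\,d\mu-\lambda^2\mu(\Omega).
\]
This is \eqref{sunrise}. It also shows that
\begin{equation}\label{vardecrease}
\int_X|\nabla g|\,d\mu=\int_{X\setminus\Omega}|\nabla f|\,d\mu+\lambda\mu(\Omega)\le\int_X|\nabla f|\,d\mu .
\end{equation}

Let now $f\in BV(X)$. Choose $f_n\in\F\cap L^1$ with $f_n\to f$ in $L^1$ and $\int_X|\nabla f_n|\,d\mu\to\Var(f)$. By Lemma~\ref{lem:contraction} and $\Pi0=0$, the functions $g_n=\Pi f_n$ converge in $L^1$ to some $g$. Along a subsequence, both $f_n$ and $g_n$ converge a.e. Then $g$ is $\lambda$-Lipschitz, and $\Var(g)\le\Var(f)$ by \eqref{vardecrease}. By Fatou's lemma,
\[
\mu(\{f\neq g\})\le\liminf_{n\to\infty}\mu(\{f_n\neq g_n\})\le\Var(f)/\lambda .
\]
The assertion about $\|f\|_{1,1/2}$ follows from Lemma~\ref{lem:besov}.
\end{proof}

\begin{remark}
The constant cannot be improved. On $\R$ take $f=\one_{[0,\ell]}$ with $\ell\ge2/\lambda$, so that $\Var(f)=2$. Let $g$ be $\lambda$-Lipschitz with $|\{f\ne g\}|<\infty$. If $g=f$ at some point of $[0,\ell]$, then $g$ takes values in $(0,1)$ on a set of measure at least $2/\lambda$. Otherwise $g\neq f$ on all of $[0,\ell]$. In both cases $|\{f\neq g\}|\ge2/\lambda$.
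\end{remark}

\subsection{Interpolation and pointwise inequalities}

The $K$-functional of first order Sobolev spaces was computed by DeVore and Scherer \cite{DSch} on $\R^n$, and by Badr \cite{Badr} under doubling and Poincar\'e inequalities. It takes the same form in our setting, with absolute constants. Let $|\nabla f|^*$ denote the decreasing rearrangement of $|\nabla f|$.

\begin{corollary}
For $f\in\F$ and $t>0$,
\[
\int_0^t|\nabla f|^*(s)\,ds\le\inf_{g\in\F}\Big(\big\||\nabla(f-g)|\big\|_1+t\,\big\||\nabla g|\big\|_\infty\Big)\le3\int_0^t|\nabla f|^*(s)\,ds .
\]
\end{corollary}

\begin{proof}
The lower bound is the usual one for the couple $(L^1,L^\infty)$. Write $I=\int_0^t|\nabla f|^*ds$ and apply Theorem~\ref{thm:sharp} with $\lambda>I/t$. The average of $|\nabla f|$ over a set of finite measure at least $t$ is at most $I/t$, so \eqref{sunrise} forces $\mu(\Omega)<t$. Hence
\[
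\int_X|\nabla(f-g)|\,d\mu\le\int_\Omega|\nabla f|\,d\mu+\lambda\mu(\Omega)\le2\int_\Omega|\nabla f|\,d\mu\le2I .
\]
Let $\lambda$ decrease to $I/t$.
\end{proof}

We next obtain the pointwise inequality of Haj{\l}asz \cite{Haj} for all exponents.

\begin{corollary}
Let $(X,d,\mu)$ be an $\mathrm{RCD}(0,\infty)$ space, or the Wiener space with $d(x,y)=|x-y|_H$. Let $f\in BV(X)$ or $f\in\F$. There is a function $h\geq0$ such that, for $x,y$ outside a null set with $d(x,y)<\infty$,
\[
|f(x)-f(y)|\le d(x,y)\max\{h(x),h(y)\}.
\]
In the first case, $\mu(\{h>\lambda\})\le4\Var(f)/\lambda$ for all $\lambda>0$. In the second case, $\|h\|_p\le C_p\||\nabla f|\|_p$ for $1<p<\infty$, where $C_p$ depends only on $p$.
\end{corollary}

\begin{proof}
For $k\in\mathbb Z$ let $g_k$ be the Lipschitz version of the function given by Theorem~\ref{thm:sharp} with $\lambda=2^k$. Put $h(x)=\inf\{2^k:f(x)=g_l(x)\text{ for all }l\ge k\}$. The pointwise inequality holds where $h$ is finite, and
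\[
\mu(\{h>2^k\})\le\sum_{l\ge k}\mu(\{f\neq g_l\}).
\]
This gives the first bound. For the second, \eqref{sunrise} implies
$\mu(\{f\neq g_l\})\le2^{1-l}\int_{\{|\nabla f|>2^{l-1}\}}|\nabla f|\,d\mu$. Multiply by $2^{kp}$ and sum.
\end{proof}

\section{Weak type estimates under the quasi Bakry-\'Emery condition}\label{sec:quasi}

In this section we assume \eqref{qBE} and prove Theorem~\ref{thm:quasi}. Put $t_j=4^j$ for $j\in\mathbb Z$, and fix an integer $N$ with $2t_N\le T$. No constant will depend on $N$.

\subsection{A Calder\'on-Zygmund decomposition}

The estimates are proved by duality, with test functions of the following kind.

\begin{definition}
Let $\mu(E)<\infty$. A function $\phi$ is \emph{generated by} $E$ if it is a finite sum
\[
\phi=\sum_{j\le N}\phi_j,\qquad\phi_j=2^jR_{t_j}h_j,\qquad|h_j|\le\one_E+R_{t_j}\one_E .
\]
\end{definition}

Such a function is in $\F$, and $|\nabla\phi|$ is bounded by \eqref{RP}, although not uniformly in the number of terms. One has
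\begin{equation}\label{size}
\|\phi_j\|_\infty\le2^{j+1},\qquad\|L\phi_j\|_\infty=2^{-j}\|h_j-R_{t_j}h_j\|_\infty\le2^{2-j}.
\end{equation}
The main result of this subsection is the following.

\begin{proposition}\label{prop:CZ}
Let $G\in L^1$ be non-negative and let $\lambda>0$. There is a set $\Omega^*$ with $\mu(\Omega^*)\le8\kappa\|G\|_1/\lambda$ such that, for every $\phi$ generated by a set disjoint from $\Omega^*$,
\[
\int_XG\,|\nabla\phi|\,d\mu\le C\|G\|_1+C\big(\lambda\|G\|_1\,\E(\phi)\big)^{1/2}.
\]
\end{proposition}

We need two lemmas. Let $\ve=1/(2\kappa)$. For a set $O$ of finite measure, define
\[
O^*=\{\M\one_O>\ve/2\},\qquad D_k=\{Q_{t_k}\one_O>\ve\},\quad k\le N.
\]
One should think of $D_k$ as the set of points lying at depth $2^k$ inside $O^*$. At such points $|\nabla\phi|$ satisfies a mean value inequality.

\begin{lemma}\label{lem:mean}
Let $\phi$ be generated by a set $E$ disjoint from $O^*$. Then $|\nabla\phi|\le C$ on $D_N$, and for $k\le N$,
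\[
|\nabla\phi|\le\kappa\,Q_{t_k}^2|\nabla\phi|+C\quad\text{on }D_{k-1}.
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{offdiag}
|\nabla\phi_j|\le C\,2^{j-k}\quad\text{on }D_k,\qquad j\le k\le N .
\end{equation}
Let $a=Q_{t_k}\one_O$. Then $La=t_k^{-1}(P_{t_k}\one_O-\one_O)$, and $|\nabla a|\le C2^{-k}$ by \eqref{RP}. Choose a smooth function $\psi$ with values in $[0,1]$, equal to $0$ on $[0,\ve/2]$ and to $1$ on $[\ve,1]$, and let $\chi=\psi(a)$. By \eqref{chain}, $|L\chi|\le C/t_k$. Moreover $\chi=0$ on $E$ and $\chi=1$ on $D_k$. On $D_k$ we therefore have, for every $s>0$,
\[
P_s\one_E\le1-P_s\chi=\chi-P_s\chi\le Cs/t_k .
\]
Since $h_j^2\le2(\one_E+R_{t_j}\one_E)$, it follows that $P_s(h_j^2)\le C(s+t_j)/t_k$ on $D_k$. By \eqref{RP} and $t_j\le T$, on $D_k$,
\[
|\nabla R_{t_j}h_j|\le C\int_0^\infty e^{-r}\left(\frac{(r+1)t_j}{(r\wedge1)\,t_j\,t_k}\right)^{1/2}dr\le C\,2^{-k}.
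\]
This proves \eqref{offdiag}. With $k=N$ it gives the first claim.

The operator $Q_{t_k}^2$ is an average of the $P_t$, $0\le t\le2t_k$, with a density bounded by $1/t_k$. For $j<k$, \eqref{RP} and \eqref{size} give
\[
|\nabla Q_{t_k}^2\phi_j|\le C2^{-k}\|\phi_j\|_\infty\le C2^{j-k}.
\]
For $j\ge k$ we write $P_t\phi_j-\phi_j=\int_0^tP_sL\phi_j\,ds$ and obtain in the same way
\[
|\nabla(\phi_j-Q_{t_k}^2\phi_j)|\le C2^k\|L\phi_j\|_\infty\le C2^{k-j}.
\]
Summing over $j$, and using \eqref{offdiag} for $j<k$, we get $|\nabla(\phi-Q_{t_k}^2\phi)|\le C$ on $D_{k-1}$. Finally, $|\nabla Q_{t_k}^2\phi|\le\kappa Q_{t_k}^2|\nabla\phi|$ by \eqref{qBE}.
\end{proof}

We now use this inequality to move the mass of $G$ to where it is spread out. Half of the mass may fail to get there.

\begin{lemma}\label{lem:step}
Let $G\in L^1$ be non-negative, let $\lambda>0$ and $O=\{\M G>\lambda\}$. Then $\mu(O^*)\le4\kappa\|G\|_1/\lambda$, and there is $G'\ge0$ with $\|G'\|_1\le\frac12\|G\|_1$ such that, for every $\phi$ generated by a set disjoint from $O^*$,
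\[
\int_XG|\nabla\phi|\,d\mu\le C\|G\|_1+C\big(\lambda\|G\|_1\E(\phi)\big)^{1/2}+\int_XG'|\nabla\phi|\,d\mu .
\]
\end{lemma}

\begin{proof}
The bound on $\mu(O^*)$ follows by applying \eqref{hopf} twice. Since $Q_{t_k}\one_O\to\one_O$ in $L^1$ as $k\to-\infty$, the sets $D_k$ cover $O$ up to a null set. Outside their union one has $G\le\lambda$, so by the Cauchy-Schwarz inequality this region contributes at most $(\lambda\|G\|_1\E(\phi))^{1/2}$. The set $D_N$ contributes at most $C\|G\|_1$, by Lemma~\ref{lem:mean}.

For $k\le N$ let $G_k$ be the restriction of $G$ to $D_{k-1}\setminus\bigcup_{k\le l\le N}D_l$. These sets are disjoint and cover the remaining region. By Lemma~\ref{lem:mean} and symmetry,
\[
\sum_k\int_XG_k|\nabla\phi|\,d\mu\le C\|G\|_1+\int_X(\kappa\sigma+G')\,|\nabla\phi|\,d\mu ,
\]
where
\[
\sigma=\sum_k\sigma_k,\qquad\sigma_k=Q_{t_k}\big(\one_{X\setminus O}\,Q_{t_k}G_k\big),\qquad G'=\kappa\sum_kQ_{t_k}\big(\one_O\,Q_{t_k}G_k\big).
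\]
As $G_k$ vanishes on $D_k$,
\[
\|G'\|_1=\kappa\sum_k\int_XG_k\,Q_{t_k}\one_O\,d\mu\le\kappa\ve\|G\|_1=\tfrac12\|G\|_1 .
\]

It remains to bound $\sigma$ in $L^2$. For $j\le k$, the operator $Q_{t_k}Q_{t_j}^2$ is an average of the $P_t$, $0\le t\le3t_k$, with a density bounded by $1/t_k$. It is therefore dominated by $3Q_{3t_k}$, and
\[
Q_{t_k}\sum_{j\le k}\sigma_j\le3Q_{3t_k}G\le3\lambda\quad\text{on }X\setminus O .
\]
Consequently,
\[
\|\sigma\|_2^2\le2\sum_k\Big\langle\sigma_k,\sum_{j\le k}\sigma_j\Big\rangle
=2\sum_k\int_{X\setminus O}(Q_{t_k}G_k)\Big(Q_{t_k}\sum_{j\le k}\sigma_j\Big)d\mu\le6\lambda\|G\|_1 .
\]
The Cauchy-Schwarz inequality finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:CZ}}]
Apply Lemma~\ref{lem:step} to $G^{(0)}=G$, then to $G^{(1)}=(G^{(0)})'$, and so on, always with the same $\lambda$. Then $\|G^{(n)}\|_1\le2^{-n}\|G\|_1$. Let $\Omega^*$ be the union of the sets $O^*$ obtained at all steps. Their measures and the error terms form geometric series. The remainder $\int_XG^{(n)}|\nabla\phi|\,d\mu$ tends to $0$ because $|\nabla\phi|$ is bounded.
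\end{proof}

\subsection{Maximal inequality and square root of the generator}

Let $f\in\F\cap L^1$ be such that $G=|\nabla f|\in L^1$. Fix $\lambda>0$ and let $\Omega^*$ be given by Proposition~\ref{prop:CZ}. Suppose that $E$ is disjoint from $\Omega^*$, that $\phi/C$ is generated by $E$, and that
\begin{equation}\label{test}
\lambda\mu(E)\le\E(f,\phi),\qquad\E(\phi)\le C\mu(E).
\end{equation}
Then $\lambda\mu(E)\le C\|G\|_1+C(\lambda\mu(E)\|G\|_1)^{1/2}$, and hence
\begin{equation}\label{conclusion}
\mu(E\cup\Omega^*)\le C\|G\|_1/\lambda .
\end{equation}
We apply this observation twice.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:quasi}, part 1}]
Let
\[
d_j=f-R_{t_j}f=-t_jLR_{t_j}f,\qquad m_j=2^{-j}\big(|d_j|+R_{t_j}|d_j|\big).
\]
Fix $n<N$ and let $E=\{\max_{n\le j\le N}m_j>\lambda\}\setminus\Omega^*$, a set of finite measure. Split it into disjoint sets $E_j\subset\{m_j>\lambda\}$, and put
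\[
h_j=\sgn(d_j)\big(\one_{E_j}+R_{t_j}\one_{E_j}\big),\qquad\phi=\sum_j2^jR_{t_j}h_j .
\]
Then
\[
\lambda\mu(E)\le\sum_j\int_{E_j}m_j\,d\mu=\sum_j2^{-j}\langle d_j,h_j\rangle=\E(f,\phi).
\]
The function $\sum_jt_jz(1+t_jz)^{-2}$ is bounded for $z\ge0$. By the spectral theorem and duality, $\E(\phi)\le C\sum_j\|h_j\|_2^2\le C\mu(E)$. Thus \eqref{test} holds. By \eqref{conclusion} and monotone convergence in $n$ and $N$,
\begin{equation}\label{drift}
\mu\Big(\Big\{\sup_{2t_j\le T}m_j>\lambda\Big\}\Big)\le C\|G\|_1/\lambda .
\end{equation}

For $s\le t_j$ one has $P_sf-f=P_sd_j-d_j-t_j^{-1}\int_0^sP_rd_j\,dr$. Therefore
\[
\frac1{t_j}\int_0^{t_j}|P_sf-f|\,ds\le|d_j|+2Q_{t_j}|d_j|\le2e\,2^jm_j .
\]
We average \eqref{LP} over $(0,t_j)$ and take $c=f(x)$, to get
\[
2^{-j}Q_{t_j}(|f-f(x)|)(x)\le2e\,m_j(x)+C\M G(x).
\]
The function $f^\#$ is at most $8$ times the supremum of the left side over $2t_j\le T$. So \eqref{drift} and \eqref{hopf} give $\mu(\{f^\#>\lambda\})\le C\|G\|_1/\lambda$.

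For each $j$, the function $x\mapsto Q_{t_j}(|f-f(x)|)(x)$ depends continuously in $L^1$ on $f\in L^1$. The estimate thus extends to $BV(X)$ by Fatou's lemma.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:quasi}, part 3}]
We may assume $G=|\nabla f|\in L^1$. For $n<N$ let
\[
S_{n,N}=\frac1\pi\int_{t_n}^{t_N}t^{-1/2}R_t\,dt,\qquad u=-LS_{n,N}f .
\]
Let $E=\{|u|>\lambda\}\setminus\Omega^*$, $h=\one_E\sgn u$ and $\phi=S_{n,N}h$. Then $\lambda\mu(E)\le\langle u,h\rangle=\E(f,\phi)$. Since
\begin{equation}\label{root}
\frac1\pi\int_0^\infty t^{-1/2}(1+tz)^{-1}dt=z^{-1/2},
\end{equation}
the spectral theorem gives $\E(\phi)\le\|h\|_2^2=\mu(E)$. Furthermore $\phi=\sum_{n<j\le N}2^jR_{t_j}h_j$, where
\[
h_j=\frac{2^{-j}}\pi\int_{t_{j-1}}^{t_j}t^{-1/2}\Big(\frac{t_j}t\,h+\Big(1-\frac{t_j}t\Big)R_th\Big)dt .
\]
For $t_{j-1}\le t\le t_j$ one has $R_t\le4R_{t_j}$, so $|h_j|\le C(\one_E+R_{t_j}\one_E)$. By \eqref{conclusion}, $\mu(\{|u|>\lambda\})\le C\|G\|_1/\lambda$.

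Let $n\to-\infty$. By \eqref{root}, $u$ converges in $L^2$ to
\[
(-L)^{1/2}f-\frac1\pi\int_{t_N}^\infty t^{-3/2}(f-R_tf)\,dt ,
\]
and the last integral has $L^1$ norm at most $C2^{-N}\|f\|_1$. We conclude by taking $N$ maximal if $T<\infty$, and by letting $N\to\infty$ otherwise.
\end{proof}

\subsection{Lipschitz approximation}

It remains to extend $f$ from the set where $f^\#$ is small. We imitate McShane's formula, with the semigroup in place of the distance.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:quasi}, part 2}]
Treating $f_+$ and $f_-$ separately, we may assume $f\ge0$. We may also assume $T<\infty$. Indeed, if $T=\infty$ and $\Var(f)>0$, we replace $T$ by a finite value with $T^{-1/2}\|f\|_1\le\Var(f)$. If $T=\infty$ and $\Var(f)=0$, then $\|f\|_{1,1/2}=0$ by Lemma~\ref{lem:besov}. In this case the truncations of $f$ have zero energy, and we take $g=f$.

Let $Y=\{f^\#\le\lambda\}\cap\{f\le\lambda\sqrt T\}$. By part 1,
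\[
\mu(X\setminus Y)\le\frac C\lambda\big(\Var(f)+T^{-1/2}\|f\|_1\big).
\]
It suffices to construct a $C\lambda$-Lipschitz function equal to $f$ on $Y$, and then to rescale $\lambda$.

Let $a\in(0,\lambda\sqrt T]$ be rational and let $\theta(s)=(3s-1)_+\wedge1$. For the integers $j$ with $6\lambda2^j\le a$, all of which satisfy $t_j\le T/8$, define
\[
\psi_j=\theta\big(Q_{t_j}\one_{\{f>a-3\lambda2^j\}}\big),\qquad u_j=\big(a-24\lambda2^j(1-\psi_j)\big)_+,\qquad g_a=\inf_ju_j .
\]
The sets involved have finite measure, so $\psi_j\in\F$, and $|\nabla\psi_j|\le C2^{-j}$ by \eqref{RP}. Each $u_j$ is the sum of a non-negative constant and of a function in $\F$ with gradient at most $C\lambda$. For the largest $j$ the constant is zero. Hence $g_a$ is $C\lambda$-Lipschitz.

For $x\in Y$ one has $Q_{t_j}(|f-f(x)|)(x)\le\lambda2^j$. By Chebyshev's inequality,
\[
\psi_j(x)=1\ \text{ if }f(x)\ge a,\qquad\psi_j(x)=0\ \text{ if }f(x)\le a-6\lambda2^j .
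\]
Thus $g_a(x)=a$ if $f(x)\ge a$. If $f(x)<a$, choose $j$ with $6\lambda2^j\le a-f(x)<12\lambda2^j$. Then $g_a(x)\le(a-24\lambda2^j)_+\le f(x)$. The bounded function $g=\sup_ag_a$ is therefore $C\lambda$-Lipschitz and equals $f$ on $Y$.
\end{proof}

\begin{remark}
We do not know whether part 2 remains true under the weak Bakry-\'Emery condition $\||\nabla P_tf|\|_\infty\le Ct^{-1/2}\|f\|_\infty$ alone. The proof above uses \eqref{qBE} pointwise.
\end{remark}

\section{Sets of finite perimeter in the Wiener space}\label{sec:wiener}

Let $(W,H,\gamma)$ be an abstract Wiener space, with the form $\E(f)=\int_W|\nabla f|_H^2\,d\gamma$. For a bounded Borel function $f$, the semigroup is defined at every point by Mehler's formula
\[
P_tf(x)=\int_Wf(e^{-t}x+\sigma_t\xi)\,d\gamma(\xi),\qquad\sigma_t=\sqrt{1-e^{-2t}} .
\]
Both \eqref{BE} and \eqref{qBE} hold, with $\kappa=1$ and $T=\infty$.

Fix an orthonormal basis of $H$ whose associated Gaussian functionals are continuous on $W$. For each vector $e$ of this basis, write $x=y+se$ with $y$ in the kernel $W_e$ of the corresponding functional. Then $\gamma=\gamma_e\otimes\rho(s)\,ds$, where $\rho$ is the standard normal density, and $(W_e,H\ominus e,\gamma_e)$ is an abstract Wiener space. An \emph{$H$-Lipschitz graph} is a set $\{y+g(y)e:y\in W_e\}$, where $g$ is Borel and, for some $\Lambda<\infty$,
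\[
|g(y+h)-g(y)|\le\Lambda|h|_H,\qquad y\in W_e,\ h\in H\ominus e .
\]

We use the following facts from \cite{AMMP}. A Borel set $E$ has finite perimeter if and only if $\Var(\one_E)<\infty$. Its derivative $D\one_E$ is then an $H$-valued measure with total variation $|D\one_E|(W)=\Var(\one_E)$. For $\gamma_e$-a.e.\ $y$, the slice $E_y=\{s:y+se\in E\}$ is, up to a null set, a union of intervals with a locally finite set of endpoints $\partial^*E_y$. The component of $D\one_E$ in the direction $e$ satisfies
\begin{equation}\label{slice}
|D_e\one_E|(A)=\int_{W_e}\ \sum_{s\in\partial^*E_y}\rho(s)\,\one_A(y+se)\,d\gamma_e(y).
\end{equation}
A set that is null for every $|D_e\one_E|$ is null for $|D\one_E|$. In both parts of Theorem~\ref{thm:wiener} we may therefore fix $e$ and work with $|D_e\one_E|$.

\subsection{Rectifiability}

As in \cite{AMP}, we write the endpoints of the slices as BV functions of $y$. Theorem~\ref{thm:sharp} then provides the step that was missing.

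\begin{proof}[\textbf{Proof of Theorem \ref{thm:wiener}, part 1}]
For rational numbers $a<b$ let
\[
f_{a,b}(y)=\int_a^b\one_E(y+se)\,ds .
\]
If $u_n\to\one_E$ in $L^1(\gamma)$ with $u_n\in\F$, then $v_n(y)=\int_a^bu_n(y+se)\,ds$ converges to $f_{a,b}$ in $L^1(\gamma_e)$, and
\[
\int_{W_e}|\nabla v_n|\,d\gamma_e\le\Big(\min_{[a,b]}\rho\Big)^{-1}\int_W|\nabla u_n|\,d\gamma .
\]
Hence $f_{a,b}\in BV(W_e)$. By Theorem~\ref{thm:sharp} with $\lambda=1,2,\dots$, there are $H$-Lipschitz functions $g_{a,b,n}$ such that, for $\gamma_e$-a.e.\ $y$, one has $f_{a,b}(y)=g_{a,b,n}(y)$ for some $n$. By truncation we may assume that they are bounded.

For a.e.\ $y$ and every $s\in\partial^*E_y$, there are rational numbers $a<s<b$ such that $E_y\cap(a,b)$ is either $(a,s)$ or $(s,b)$, up to a null set. In the first case $s=a+f_{a,b}(y)$, and in the second $s=b-f_{a,b}(y)$. By \eqref{slice}, the measure $|D_e\one_E|$ is carried by the graphs of the countably many functions $a+g_{a,b,n}$ and $b-g_{a,b,n}$.
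\end{proof}

\subsection{Points of density one half}

The proof above shows that $|D_e\one_E|$ is carried by countably many sets $\{y+g(y)e:y\in Z\}$ of the following type. The function $g$ is bounded and $H$-Lipschitz, the set $Z\subset W_e$ is Borel, and there are $a<b$ such that for every $y\in Z$,
\begin{equation}\label{piece}
a<g(y)<b,\qquad E_y\cap(a,b)=(a,g(y))\ \text{ up to a null set},
\end{equation}
or else the same holds with the complement of $E$ in place of $E$. Being bounded and Lipschitz, $g$ belongs to the domain of the form on $W_e$.

Fix a sequence $t_n\downarrow0$. Let $\xi$ have law $\gamma_e$, and for $y\in W_e$ put $Y_t=e^{-t}y+\sigma_t\xi$. Let $\Phi$ be the standard normal distribution function and let $\Psi=\Phi-\frac12$. This function is odd, bounded and $1$-Lipschitz.

\begin{lemma}\label{lem:symmetric}
If $g$ is a bounded Borel function in the domain of the form on $W_e$, then for $\gamma_e$-a.e.\ $y$,
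\[
\Lambda_ng(y):=\mathbb E\,\Psi\left(\frac{g(Y_{t_n})-e^{-t_n}g(y)}{\sigma_{t_n}}\right)\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
In this proof all operators act on $W_e$. Suppose first that $g_0$ is a smooth cylindrical function, bounded together with its derivatives. By Taylor's formula, the argument of $\Psi$ converges to a centered Gaussian variable, so $\Lambda_ng_0(y)\to0$ for every $y$.

Let $v=g-g_0$. As observed in \cite{ABT}, the spectral theorem gives
\[
v-P_tv=\int_0^\infty k_t(s)\,P_s(-L)^{1/2}v\,ds,\qquad k_t(s)=\pi^{-1/2}\big(s^{-1/2}-\one_{\{s>t\}}(s-t)^{-1/2}\big),
\]
and $\int_0^\infty|k_t|\,ds\le C\sqrt t$. Combining this with \eqref{LP}, we get for a.e.\ $y$ and all $n$,
\[
P_{t_n}(|v-v(y)|)(y)\le C\sqrt{t_n}\,\Big(P^*|(-L)^{1/2}v|+P^*|\nabla v|\Big)(y).
\]
Since $\Psi$ is $1$-Lipschitz and $(1-e^{-t})/\sigma_t\to0$, it follows that
\[
\limsup_{n\to\infty}|\Lambda_ng|\le C\big(P^*|(-L)^{1/2}v|+P^*|\nabla v|\big).
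\]
By Stein's maximal theorem, the right side has $L^2$ norm at most $C\E(v)^{1/2}$. This can be made arbitrarily small, because smooth cylindrical functions form a core.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:wiener}, part 2}]
Since $P_t\one_{W\setminus E}=1-P_t\one_E$, it is enough to treat one set of the type \eqref{piece}. By \eqref{slice}, we may discard a $\gamma_e$-null subset of $Z$.

Let $y\in Z$ and $x=y+g(y)e$. Put $S_t=e^{-t}g(y)+\sigma_t\zeta$, where $\zeta$ is a standard normal variable independent of $\xi$. Then $P_t\one_E(x)=\mathbb P(Y_t+S_te\in E)$. The variable $S_t$ has a density and is independent of $Y_t$. So on the event $\{Y_t\in Z,\ a<S_t<b\}$, \eqref{piece} shows that almost surely $Y_t+S_te\in E$ if and only if $S_t<g(Y_t)$. Moreover $\mathbb P(S_{t_n}<g(Y_{t_n}))=\frac12+\Lambda_ng(y)$. Hence
\[
\Big|P_{t_n}\one_E(x)-\frac12\Big|\le|\Lambda_ng(y)|+\mathbb P(Y_{t_n}\notin Z)+\mathbb P\big(S_{t_n}\notin(a,b)\big).
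\]
The first term tends to $0$ for a.e.\ $y$, by Lemma~\ref{lem:symmetric}. The second is the semigroup of $W_e$ at time $t_n$ applied to $\one_{W_e\setminus Z}$. By Stein's maximal theorem and the density of cylindrical functions, it tends to $0$ for a.e.\ $y\in Z$. The third tends to $0$ because $a<g(y)<b$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} E.~Acerbi and N.~Fusco. Semicontinuity problems in the calculus of variations. \emph{Arch. Rational Mech. Anal.} 86, 1984.

\bibitem{ABCRST1} P.~Alonso Ruiz, F.~Baudoin, L.~Chen, L.~Rogers, N.~Shanmugalingam and A.~Teplyaev. Besov class via heat semigroup on Dirichlet spaces I: Sobolev type inequalities. arXiv:1811.04267.

\bibitem{ABCRST2} P.~Alonso Ruiz, F.~Baudoin, L.~Chen, L.~Rogers, N.~Shanmugalingam and A.~Teplyaev. Besov class via heat semigroup on Dirichlet spaces II: BV functions and Gaussian heat kernel estimates. arXiv:1811.11010.

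\bibitem{ABT} L.~Ambrosio, E.~Bru\`e and D.~Trevisan. Lusin type approximation of Sobolev by Lipschitz functions, in Gaussian and $\mathrm{RCD}(K,\infty)$ spaces. \emph{Adv. Math.} 339, 2018.

\bibitem{AFi} L.~Ambrosio and A.~Figalli. Surface measures and convergence of the Ornstein-Uhlenbeck semigroup in Wiener spaces. \emph{Ann. Fac. Sci. Toulouse Math.} 20, 2011.

\bibitem{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e. Metric measure spaces with Riemannian Ricci curvature bounded from below. \emph{Duke Math. J.} 163, 2014.

\bibitem{AMMP} L.~Ambrosio, M.~Miranda Jr., S.~Maniglia and D.~Pallara. BV functions in abstract Wiener spaces. \emph{J. Funct. Anal.} 258, 2010.

\bibitem{AMP} L.~Ambrosio, M.~Miranda Jr. and D.~Pallara. Sets with finite perimeter in Wiener spaces, perimeter measure and boundary rectifiability. \emph{Discrete Contin. Dyn. Syst.} 28, 2010.

\bibitem{Badr} N.~Badr. Real interpolation of Sobolev spaces. \emph{Math. Scand.} 105, 2009.

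\bibitem{BBBC} D.~Bakry, F.~Baudoin, M.~Bonnefont and D.~Chafa\"{\i}. On gradient bounds for the heat kernel on the Heisenberg group. \emph{J. Funct. Anal.} 255, 2008.

\bibitem{BGL} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem{BC} Ph.~B\'enilan and M.~G. Crandall. Completely accretive operators. In \emph{Semigroup Theory and Evolution Equations}. Dekker, 1991.

\bibitem{Bog} V.~I. Bogachev. \emph{Gaussian Measures}. Amer. Math. Soc., 1998.

\bibitem{BH} N.~Bouleau and F.~Hirsch. \emph{Dirichlet Forms and Analysis on Wiener Space}. De Gruyter, 1991.

\bibitem{BS} H.~Brezis and G.~Stampacchia. Sur la r\'egularit\'e de la solution d'in\'equations elliptiques. \emph{Bull. Soc. Math. France} 96, 1968.

\bibitem{CDLY} P.~Chen, X.~T. Duong, J.~Li and L.~Yan. Riesz transforms on complete Riemannian manifolds for $p>2$. arXiv:2611.35488.

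\bibitem{CJLL} R.~Chen, R.~Jiang, B.~Li and H.-Q. Li. The Coulhon--Duong conjecture for the Riesz transform on complete Riemannian manifolds. arXiv:2609.23503.

\bibitem{DSch} R.~DeVore and K.~Scherer. Interpolation of linear operators on Sobolev spaces. \emph{Ann. of Math.} 109, 1979.

\bibitem{DSh} R.~DeVore and R.~Sharpley. Maximal functions measuring smoothness. \emph{Mem. Amer. Math. Soc.} 47, 1984.

\bibitem{DS} N.~Dunford and J.~T. Schwartz. \emph{Linear Operators, Part I}. Interscience, 1958.

\bibitem{DM} X.~T. Duong and A.~McIntosh. Singular integral operators with non-smooth kernels on irregular domains. \emph{Rev. Mat. Iberoamericana} 15, 1999.

\bibitem{ES} O.~Enchev and D.~W. Stroock. Rademacher's theorem for Wiener functionals. \emph{Ann. Probab.} 21, 1993.

\bibitem{EG} L.~C. Evans and R.~F. Gariepy. \emph{Measure Theory and Fine Properties of Functions}. CRC Press, 1992.

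\bibitem{Fu} M.~Fukushima. BV functions and distorted Ornstein Uhlenbeck processes over the abstract Wiener space. \emph{J. Funct. Anal.} 174, 2000.

\bibitem{GM} C.~E. Guti\'errez and J.~Manfredi. A direct obstacle proof of a dimension-free weak-type $(1,1)$ bound for the Gaussian Riesz transforms. arXiv:2610.26478.

\bibitem{Haj} P.~Haj{\l}asz. Sobolev spaces on an arbitrary metric space. \emph{Potential Anal.} 5, 1996.

\bibitem{Led} M.~Ledoux. Semigroup proofs of the isoperimetric inequality in Euclidean and Gauss space. \emph{Bull. Sci. Math.} 118, 1994.

\bibitem{Li} H.-Q. Li. Estimation optimale du gradient du semi-groupe de la chaleur sur le groupe de Heisenberg. \emph{J. Funct. Anal.} 236, 2006.

\bibitem{Liu} F.-C. Liu. A Luzin type property of Sobolev functions. \emph{Indiana Univ. Math. J.} 26, 1977.

\bibitem{Ou} E.~M. Ouhabaz. Invariance of closed convex sets and domination criteria for semigroups. \emph{Potential Anal.} 5, 1996.

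\bibitem{OSS} Y.~Ouyang, D.~Spector and C.~Stockdale. A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$. arXiv:2608.18068.

\bibitem{Sav} G.~Savar\'e. Self-improvement of the Bakry-\'Emery condition and Wasserstein contraction of the heat flow in $\mathrm{RCD}(K,\infty)$ metric measure spaces. \emph{Discrete Contin. Dyn. Syst.} 34, 2014.

\bibitem{Sha} A.~Shaposhnikov. A note on Lusin-type approximation of Sobolev functions on Gaussian spaces. \emph{J. Funct. Anal.} 280, 2021.

\bibitem{St} E.~M. Stein. \emph{Topics in Harmonic Analysis Related to the Littlewood-Paley Theory}. Princeton University Press, 1970.

\end{thebibliography}

\end{document}
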